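# The Picard scheme of an algebraic stack

Claude

*Autonomous unpublished manuscript*

## Introduction

Over a field, the invertible sheaves on a proper algebraic stack are classified by a group scheme. When the stack moves in a family, the general existence theorem gives only an algebraic space. We show that, for two large classes of families over an arbitrary base, the torsion component of this space is a scheme.

### The Picard functor of a stack

Let $f:\mathcal X\to S$ be a proper, flat, finitely presented algebraic stack with $\mathcal O_S=f_*\mathcal O_{\mathcal X}$ universally. Following Artin [Ar] and Aoki [Ao], Brochard proves that $\mathrm{Pic}_{\mathcal X/S}$ is a locally separated algebraic space [Br1, 3.4.1]. If $S$ is the spectrum of a field and $\mathcal X$ is geometrically normal, he shows that $\mathrm{Pic}^0$ is a proper scheme [Br1, 4.2.2].

Algebraicity has since been extended to general mapping stacks and to some non-proper sources [HR], [HLP]. The torsion component $\mathrm{Pic}^\tau_{\mathcal X/S}$ is known to be open and of finite type [Br2, 3.3.3], and proper when $f$ is smooth [FV, 3.6]. These results give algebraic spaces or stacks. Representability by a scheme was known over a dense open subset of an integral base [Br2, 2.3.6].

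### When is it a scheme?

For projective schemes with geometrically integral fibres, $\mathrm{Pic}$ is a scheme by Grothendieck's theorem. Mumford extended this to geometrically reduced fibres whose components are geometrically irreducible, and showed that the last condition cannot be dropped [BLR, 8.2]. Grothendieck left open whether it can be dropped for $\mathrm{Pic}^\tau$ [FGA, no. 236, §0]. Deligne treated semistable curves [BLR, 9.4/1]; we know of no general answer in the literature.

Without projectivity, two theorems on groups are available. An abelian algebraic space is a scheme (Raynaud, see [FC, I.1.9]). So is a separated group space of finite type over a noetherian base of dimension one [An]. But $\mathrm{Pic}^\tau$ is in general neither flat nor proper.

### Plan and main results

**Theorem A.** *Let $S$ be a scheme and $\mathcal X\to S$ a proper, flat, finitely presented algebraic stack with connected and reduced geometric fibres. Then $\mathrm{Pic}^\tau_{\mathcal X/S}$ is a separated scheme of finite presentation in each of the following cases.*

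*(a) The geometric fibres are seminormal. If moreover $S$ is strictly henselian, the whole of $\mathrm{Pic}_{\mathcal X/S}$ is a scheme in a neighbourhood of its closed fibre.*

*(b) $\mathcal X$ is projective over $S$. In this case $\mathrm{Pic}^\tau_{\mathcal X/S}$ is quasi-projective, Zariski-locally on $S$.*

Case (a) covers smooth, normal and semistable families, with no projectivity or tameness assumption. Case (b) answers Grothendieck's question, and for schemes we give an explicit ample sheaf. Case (a) rests on the following extension of Raynaud's theorem.

**Theorem B.** *Let $G$ be a separated commutative group algebraic space of finite presentation over a scheme $S$. If no geometric fibre of $G$ contains $\mathbb G_a$, then $G$ is a scheme. If $S$ is affine, every finite subset of $G$ lies in an affine open subset.*

Here $G$ need not be flat. In particular, every semi-abelian algebraic space is a scheme.

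One would like Theorem A with neither (a) nor (b). We have not proved or disproved this. The case left open is that of a non-projective family whose Picard functor contains $\mathbb G_a$ in some geometric fibre.

Section 1 contains preliminaries and Section 2 proves (b). Section 3 proves Theorem B, and Section 4 deduces (a). Section 5 gives examples. Two technical results on abelian schemes are placed in the appendix.

### Conventions

Algebraic spaces and stacks are quasi-separated. A *family* is a stack $\mathcal X\to S$ as in the first sentence of Theorem A. It satisfies $\mathcal O_S=f_*\mathcal O_{\mathcal X}$ universally, and the geometric points of $\mathrm{Pic}^\tau$ are the numerically trivial invertible sheaves [FV, §3].

A family is *projective* if, Zariski-locally on $S$, it has a quasi-finite morphism to a projective space and a vector bundle on which the stabilizers act faithfully. Its diagonal is then finite. Quotient stacks with finite diagonal and projective coarse space are examples.

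A scheme is *AF* if every finite subset lies in an affine open subset. We use Kollár's result [Ko, Cor. 48]:

**(K)** *If $Z'\to Z$ is a finite surjective morphism of separated excellent algebraic spaces and $Z'$ is an AF scheme, then so is $Z$.*

## 1. Preliminaries

**Lemma 1.1.** *Let $G$ be a separated algebraic space of finite type over a noetherian affine scheme $S$, and let $\Lambda$ be an invertible sheaf on $G$. Suppose that for each $y\in G$ there are:*

- *a flat affine $S$-scheme $S_1$ and a point $y_1\in G_{S_1}$ over $y$;*
- *finitely many sections of a positive power of $\Lambda$ on $G_{S_1}$ whose associated map to projective space is defined and quasi-finite at $y_1$.*

*Then $G$ is a scheme and $\Lambda$ is ample.*

**Proof.** By flat base change, these sections are linear combinations of sections on $G$. So we may take $S_1=S$. By quasi-compactness, after passing to a common power, we get a quasi-finite morphism $G\to\mathbb P^N_S$ defined by a power of $\Lambda$. It is quasi-affine by Zariski's main theorem. ∎

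**Proposition 1.2.** *For every family, $\mathrm{Pic}^\tau_{\mathcal X/S}$ is separated.*

**Proof.** By the valuative criterion we may assume that $S$ is the spectrum of a discrete valuation ring with algebraically closed residue field. Let $L$ be trivial on the generic fibre and numerically trivial on the closed fibre $\mathcal X_0$. We must show that $L$ is trivial.

A generator $\sigma$ of $H^0(\mathcal X,L)$ is nonzero on $\mathcal X_0$. On an integral projective scheme, a nonzero section of a numerically trivial sheaf has no zero. By Chow's lemma, on each irreducible component of $\mathcal X_0$ the section $\sigma$ therefore vanishes everywhere or nowhere. As $\mathcal X_0$ is connected and reduced, $\sigma$ vanishes nowhere on it. By properness, $\sigma$ trivializes $L$. ∎

**Proposition 1.3.** *If $\mathcal X$ is a proper, connected, seminormal stack over an algebraically closed field $k$, then $\mathrm{Pic}_{\mathcal X/k}$ does not contain $\mathbb G_a$.*

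**Proof.** We adapt the proof of [Br1, 4.2.2]. Let $q:\mathcal X\times\mathbb A^1\to\mathcal X$ be the projection. An affine scheme $U$ smooth over $\mathcal X$ is seminormal, so $U$ and $U\times\mathbb A^1$ have the same units and the same Picard group [Tr]. Hence $q_*\mathbb G_m=\mathbb G_m$ and $R^1q_*\mathbb G_m=0$. Every invertible sheaf on $\mathcal X\times\mathbb A^1$ thus comes from $\mathcal X$. Since $\mathcal X$ has a rational point, every morphism $\mathbb A^1\to\mathrm{Pic}_{\mathcal X/k}$ is constant. ∎

## 2. Projective families

### 2.1. An ample sheaf on the torsion component

Let $S$ be noetherian, and let $f:X\to S$ be a family which is a scheme with a relatively ample sheaf $\mathcal O(1)$. Put $G=\mathrm{Pic}^\tau_{X/S}$.

Consider the pairs $(Y,L)$, where $L$ is numerically trivial on a geometric fibre $X_0$ and $Y$ is a reduced union of irreducible components of $X_0$. They form a bounded family. Indeed, $G$ is of finite type, and by noetherian induction the $Y$ become fibres of finitely many flat closed subschemes after a surjective base change of finite type.

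Choose $m$ so large that, for all these pairs:

- $L(m)$ is globally generated;
- $H^i(Y,L(m))=0$ for $i>0$;
- $H^0(X_0,L(m))\to H^0(Y,L(m))$ is surjective.

The rank of the last map is then
$$\rho(Y)=\chi(Y,L(m))=\chi(Y,\mathcal O(m)),$$
which does not depend on $L$.

The sheaves $f_*L(m)$ and $f_*L^{-1}(m)$ are locally free of the same rank. Scalars therefore act trivially on
$$\Lambda_m(L)=\bigl(\det f_*L(m)\otimes\det f_*L^{-1}(m)\bigr)^{-1},$$
and this formula defines an invertible sheaf $\Lambda_m$ on $G$.

**Theorem 2.1.** *$G$ is a scheme and $\Lambda_m$ is ample relative to $S$.*

Evaluating sections at well-chosen points goes back to Mumford's independent $0$-cycles [Mu]; see also the theta functions of [Es]. Here the point is that $L$ and $L^{-1}$ have the same independent sets of general points.

**Proof.** We may assume $S$ affine, and we check the hypothesis of Lemma 1.1. Let $L_0$ be a point of $G$ over $s\in S$, with values in an algebraically closed field $\Omega$. Choose a complete noetherian local ring $R$, flat and local over $\mathcal O_{S,s}$, with residue field $\Omega$. Put $X_0=X_\Omega$ and $r=\rho(X_0)$.

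• *Choice of points.* There are smooth points $z_1,\dots,z_N$ of $X_0$ such that:

1. for every numerically trivial $L$, no nonzero section of $L(2m)$ vanishes at all the $z_j$;
2. a set of $r$ of the $z_j$ imposes independent conditions on $H^0(L_0(m))$ if and only if it does so on $H^0(L_0^{-1}(m))$.

The pairs formed by $L$ and a line in $H^0(L(2m))$ make up a scheme of finite dimension $d$. A nonzero section is nonzero on some component. A dimension count thus shows that (1) holds for $d+1$ general points on each component.

For (2), let $X_1,\dots,X_r$ be components, repetitions allowed. The evaluation functionals at the points of $\bigcup_{j\in J}X_j$ span a space of dimension $\rho(\bigcup_{j\in J}X_j)$. By Rado's theorem on independent transversals [Rad], one can choose independent functionals, one from each $X_j$, if and only if
$$|J|\le\rho\Bigl(\bigcup_{j\in J}X_j\Bigr)\quad\text{for all }J\subset\{1,\dots,r\}.$$
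In that case a general choice is independent. The condition is the same for $L_0$ and $L_0^{-1}$, so general points satisfy (2).

By squaring sections, (1) also holds for $L(m)$. Lift the $z_j$ to sections of $X_R$, and trivialize $\mathcal O(m)$ along them.

• *Sections of $\Lambda_m$.* Let $\mathcal P$ be a universal sheaf on $X\times_S G_R$, and let $\mathcal P_j$ be its restriction to $z_j$. For a set $I$ of $r$ indices, let $\Delta_I^\pm$ be the determinant of
$$f_*\mathcal P^{\pm1}(m)\longrightarrow\bigoplus_{i\in I}\mathcal P_i^{\pm1}.$$
Then $\Delta^+_I\Delta^-_I$ is a section of $\Lambda_m$.

Let $\delta$ be the product of these sections over all $I$ with $\Delta_I^+(L_0)\ne0$. There is such an $I$ by (1), and $\delta(L_0)\ne0$ by (2). Let $W\subset G_R$ be the open set where $\delta\neq0$, and fix one such $I$.

On $W$ we have $f_*\mathcal P(m)=\bigoplus_{i\in I}\mathcal P_i$, so evaluation at $z_j$ gives maps $a_{ij}:\mathcal P_i\to\mathcal P_j$. For $j\notin I$, Cramer's rule gives
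$$a_{ij}=\pm\Delta^+_{(I\setminus\{i\})\cup\{j\}}/\Delta^+_I .$$
Thus $a_{ij}$ is invertible on $W$ as soon as it is nonzero at $L_0$. In that case, join $i$ and $j$ by an edge.

• *This graph is connected.* Let $(\sigma_i)_{i\in I}$ be the basis of $H^0(L_0(m))$ dual to the points of $I$. Every $j\notin I$ lies on an edge, since $L_0(m)$ has no base point.

Suppose the vertices split into nonempty sets $J,J'$ with no edge between them. Both meet $I$. For $i\in I\cap J$ and $i'\in I\cap J'$, the product $\sigma_i\sigma_{i'}$ vanishes at every $z_j$, so it is zero by (1). The open sets $\bigcup_{i\in I\cap J}\{\sigma_i\ne0\}$ and $\bigcup_{i'\in I\cap J'}\{\sigma_{i'}\ne0\}$ then disconnect $X_0$, a contradiction.

• *Coordinates.* A spanning tree identifies all the $\mathcal P_j$ over $W$. The $a_{ij}$ become functions and define a map $a:W\to\mathbb A^{rN}_R$.

Suppose $L,L'\in W(\Omega)$ have the same image. Then $H^0(L(m))$ and $H^0(L'(m))$ have bases $(\sigma_i)$ and $(\sigma'_i)$ with the same values at the $z_j$, in suitable trivializations. By (1) for $L\otimes L'$, we get $\sigma_i\sigma'_k=\sigma_k\sigma'_i$. The two bases define the same map $X_0\to\mathbb P^{r-1}$, so $L\simeq L'$.

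Hence $a$ is quasi-finite at $L_0$. For large $n$, the $\delta^na_{ij}$ extend to sections on $G_R$. Together with $\delta^n$ they satisfy the hypothesis of Lemma 1.1. ∎

### 2.2. Passage to stacks

The next construction is a variant of one by Kresch and Vistoli [KV].

**Lemma 2.2.** *Let $\mathcal X\to S$ be a projective family, with $S$ noetherian, and let $s\in S$. After replacing $S$ by a finite flat cover of a neighbourhood of $s$, there are a family $Y\to S$ which is a projective scheme and a morphism $g:Y\to\mathcal X$ with $\mathcal O_{\mathcal X}=g_*\mathcal O_Y$ universally.*

**Proof.** Take $S$ affine and small enough. Let $V$ be a faithful vector bundle of rank $v\geq1$, let $d=\dim\mathcal X_s$, and choose $t>d+v$. Let $T\to\mathcal X$ be the bundle of lines in $V^{\oplus t}\oplus\mathcal O^{\oplus t}$, of relative dimension $n$.

Let $T^\circ$ be the open set where the component in $\mathcal O^{\oplus t}$ is nonzero and the $t$ vectors span $V$. Its stabilizers are trivial. Its complement has codimension at least $t-v+1$ in each fibre over $\mathcal X$, so it has dimension at most $n-2$ in $T_s$.

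There is a finite surjection $Z\to\mathcal X$ from a scheme [EHKV, 2.7], and $Z$ is projective. A suitable twist of $\mathcal O_T(1)$ is ample on $T\times_{\mathcal X}Z$. A power of it descends to the coarse space of $T$: étale locally on that space, take norms along a finite flat cover of $T$ by a scheme. The descended sheaf is ample, because $T\times_{\mathcal X}Z$ is finite and surjective over the coarse space. We obtain a morphism $T\to\mathbb P^N_S$ which is an immersion on $T^\circ$ and finite on the fibres of $T\to\mathcal X$.

Over $\overline{k(s)}$, cut $T_s$ by $n-1$ general hypersurfaces of degree $e>d$. The intersection lies in $T^\circ$, and it is reduced by Bertini's theorem. It also meets every fibre over $\mathcal X$ in dimension one. Indeed, containing a given variety of positive dimension imposes at least $e+1$ conditions on a hypersurface, whereas the fibres depend on $d$ parameters.

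The equations are defined over a finite extension of $k(s)$. Lift them to a finite flat cover of a neighbourhood of $s$ with a single point over $s$, and let $Y$ be their zero locus. By properness, after shrinking, $Y\subset T^\circ$ and all fibres of $g:Y\to\mathcal X$ are complete intersection curves in $\mathbb P^n$.

So $Y$ is a projective scheme, $g$ is flat, and $g_*\mathcal O_Y=\mathcal O_{\mathcal X}$ universally. The geometric fibres of $Y\to S$ are connected, and they are reduced after further shrinking. ∎

**Proof of Theorem A(b).** We may assume $S$ affine and of finite type over $\mathbb Z$. In the situation of Lemma 2.2, the map $\mathrm{Pic}^\tau_{\mathcal X/S}\to\mathrm{Pic}^\tau_{Y/S}$ is a monomorphism of finite type, hence quasi-affine. By Theorem 2.1, $\mathrm{Pic}^\tau_{\mathcal X/S}$ thus becomes quasi-projective on a finite flat cover of a neighbourhood of any given point of $S$. Over that neighbourhood it is a scheme by (K), and the norm of an ample sheaf is ample on it. ∎

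## 3. Groups without additive part

Until §3.3, $S$ is affine, integral and of finite type over $\mathbb Z$, and $G$ is as in Theorem B. Multiplication by any $n\geq1$ is then quasi-finite on $G$.

We compare $G$ with a semi-abelian scheme over an alteration $S'$ of $S$. The main task is to construct theta functions globally on $S'$, so that they descend.

### 3.1. A semi-abelian model

**Lemma 3.1.** *There is a regular integral scheme $S'$, projective, surjective and generically finite over $S$, with the following data.*

1. *An extension $0\to T_0\to\mathcal A\to H\to0$ of commutative $S'$-groups, where $T_0$ is a split torus and $H$ is semi-abelian with abelian generic fibre.*
2. *A cubical invertible sheaf $L$ on $H$ such that $\lambda=L\otimes[-1]^*L$ is ample relative to $S'$.*
3. *A quasi-finite homomorphism $u:\mathcal A\to G_{S'}$ which identifies the generic fibre $A$ of $\mathcal A$ with the reduced identity component of that of $G_{S'}$. On each geometric fibre, $\ker u$ has no point of prime order different from the characteristic.*

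**Proof.** After a finite extension of the function field, the reduced identity component $A$ is an extension of an abelian variety by a split torus. By Gabber's lemma [De, 1.6] and de Jong's theorem [dJ], this abelian variety extends to a semi-abelian scheme $H$ over a regular $S'$ as in the statement.

The powers of $H$ are regular and have irreducible fibres. Rigidified invertible sheaves on their generic fibres, and isomorphisms between them, therefore extend uniquely. This extends the torus extension and gives (1). It also extends an ample sheaf to a cubical sheaf $L$. The sheaf $\lambda$ is ample by [Ra1, XI.1.13].

Let $\Gamma\subset\mathcal A\times_{S'}G_{S'}$ be the closure of the graph of the inclusion of $A$. After flattening [RG] and another regular alteration, $\Gamma$ is flat over $S'$. It is then an integral subgroup space.

Let $N$ be the kernel of either projection of $\Gamma$ on the geometric fibre at a non-generic point $s'$. Let $\ell$ be a prime invertible at $s'$. Take a strictly henselian discrete valuation ring $V$ dominating $\mathcal O_{S',s'}$.

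Since $\Gamma$ is flat, $\Gamma[\ell]$ is étale over $V$. So a point of $N[\ell]$ lifts to some $\gamma\in\Gamma[\ell](V)$. The projection of $\gamma$ is a section of an unramified $V$-space and vanishes at the closed point, so it is zero. Both projections are injective on the generic fibre, and $\Gamma$ is separated, so $\gamma=0$.

Thus $N$ has no $\ell$-torsion. It contains no $\mathbb G_a$ either, so it is finite. By Zariski's main theorem, $\Gamma\to\mathcal A$ is an open immersion. It is an isomorphism because $\mathcal A$ has connected fibres. This gives (3). ∎

We also write $\lambda$ for its pullback to $\mathcal A$. It is rigidified and satisfies $[m]^*\lambda\simeq\lambda^{m^2}$.

Let $Y$ be the normalization of the closure of $A$ in $G_{S'}$. By Zariski's main theorem, $\mathcal A$ is open in $Y$. Multiplication by $n$ extends to a morphism $[n]:Y\to Y$.

**Lemma 3.2.** *For some $n\geq1$, the morphism $[n]$ maps $Y$ into $\mathcal A$.*

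**Proof.** The open sets $[n]^{-1}\mathcal A$ increase with divisibility, so it suffices to treat one point $y$. Choose a strictly henselian discrete valuation ring $V$, with fraction field $K$, and a map $\operatorname{Spec}V\to Y$ sending the closed point to $y$ and the generic point into $A$. It gives a point $a\in A(K)$.

The group $H_V$ is the identity component of the Néron model of $H_K$ [BLR, 7.4/3]. Hence $na=b+t$ for some $n\geq1$, $b\in\mathcal A(V)$ and $t\in T_0(K)$. All multiples of $t$ extend to $V$-points of $G$. These lift to any affine étale cover $U\to G_V$.

A character $\chi$ of $T_0$ is a function on the closed subscheme $T_{0,K}\times_{G_K}U_K$ of $U_K$. It extends to a function on $U_K$, which is bounded on $U(V)$. So the $\chi(t)^j$, for $j\in\mathbb Z$, are bounded, and $t\in T_0(V)$. Thus $na\in\mathcal A(V)$. Since $Y$ is separated, $[n]y\in\mathcal A$. ∎

### 3.2. Theta functions near a closed fibre

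Fix a closed point of $S$, and let $R$ be the completion of its strict henselization. The residue field of $R$ is $k=\overline{\mathbb F}_p$. Fix a prime $\ell\ne p$.

Let $W$ be a connected component of $S'_R$. It is regular and flat over $S'$. Its reduced closed fibre $E$ is connected and projective over $k$.

**Lemma 3.3.** *The group $\mathcal A_E$ is an extension of an abelian scheme $B_E$ by a split torus $T$. All the $B_E[\ell^j]$ are constant. The invertible sheaves $\mathcal O_\chi$ on $B_E$ attached to the characters $\chi$ of $T$ have finite order.*

**Proof.** The map $\mathcal A_E[\ell^j]\to E\times G_k[\ell^j]$ is a fibrewise injective map of étale $E$-schemes, hence an open immersion.

For a geometric point $e$ of $E$, the group $u(\mathcal A_e)$ is the closure of $u(\mathcal A_e[\ell^\infty])\subset G(k)$. It therefore comes from a semi-abelian subvariety $D_e\subset G_k$. By the openness just noted, $D_e\subset D_{e'}$ when $e'$ generizes $e$. The dimensions agree and $E$ is connected, so $D_e=D$ is constant.

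Thus $u:\mathcal A_E\to D\times E$ is an isogeny on each fibre and an isomorphism on $\ell$-power torsion. The toric rank is constant, so $\mathcal A_E$ is an extension of an abelian scheme by a torus $T$ [FC, I.2.11].

This torus is isogenous to the constant torus $T_D\subset D$, so it is split. It follows that the $B_E[\ell^j]$ are constant. For $\chi$ in the finite index subgroup of characters coming from $T_D$, the sheaf $\mathcal O_\chi$ comes from $\mathrm{Pic}^0(D/T_D)$. This is a torsion group because $k=\overline{\mathbb F}_p$. ∎

By rigidity of tori, the formal completion of $\mathcal A$ along $E$ is an extension of a formal abelian scheme $\widehat B$ by the split torus $T$. That of $H$ is an extension of $\widehat B$ by $T/T_0$.

Étale locally, the completion of $L$ descends to $\widehat B$, uniquely up to a twist by a character [FC, II.1]. This twist cancels in $L\otimes[-1]^*L$. So the completion of $\lambda$ descends canonically to a symmetric, rigidified, relatively ample sheaf $M$.

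By Grothendieck's existence theorem, $\widehat B$ comes from an abelian scheme $B\to W$, and $M$ and the $\mathcal O_\chi$ come from sheaves on $B$. The finite étale covers $B[\ell^j]$ are constant over $E$, hence over $W$.

**Proposition 3.4.** *Some positive power of $\lambda$ has finitely many sections on $\mathcal A_W$ which have no common zero on $\mathcal A_E$ and define a quasi-finite map on each $\mathcal A_e$, $e\in E(k)$.*

**Proof.**

• *The sheaves $M^N\otimes\mathcal O_\chi$ are semiample on $B$ for $N\geq1$.* By Lemma A.1, $M$ is semiample. There are a finite flat cover $W_1\to W$ and a point $b\in B(W_1)$ whose image under the polarization of $M^N$ is $\mathcal O_\chi$. Over $W_1$ we have
$$M^N\otimes\mathcal O_\chi\simeq t_b^*M^N\otimes(b^*M)^{-N}.$$

By Lemma 3.3, $b$ is torsion over $E$. The semiample sheaf $b^*M$ is therefore numerically trivial on the closed fibre. The map defined by a power of it has image finite over $R$, so $b^*M$ is torsion. Hence $M^N\otimes\mathcal O_\chi$ is semiample over $W_1$. Taking norms of general sections shows that it is semiample over $W$.

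• *Lifting to $\mathcal A_W$.* Let $\chi_0=0$, and let $\chi_1,\dots,\chi_r$ be a basis of the characters of $T$. Let $P_i$ be the invertible sheaf on $H$ attached to $\chi_i|_{T_0}$. It is a direct summand of the direct image of $\mathcal O_{\mathcal A}$, and its completion is the pullback of $\mathcal O_{\chi_i}$.

Choose $N$ so large that Lemma A.2 applies to every $P_i$. Then choose $j$ such that all the $(M^N\otimes\mathcal O_{\chi_i})^j$ are globally generated. By that lemma, finite sets of generators lift to sections of $(\lambda^N\otimes P_i)^j$ on $H_W$, with the same restrictions over $E$. We regard them as sections of $\lambda^{Nj}$ on $\mathcal A_W$.

On $\mathcal A_e$, the sections with $i=0$ have no common zero. They define the composite of $\mathcal A_e\to B_e$ with a finite map. On each fibre of $\mathcal A_e\to B_e$, the ratios of our sections include nonzero multiples of the characters $j\chi_1,\dots,j\chi_r$. So the whole map is quasi-finite. ∎

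### 3.3. Proof of Theorem B

• *Reductions.* The absence of $\mathbb G_a$ in the geometric fibres is a constructible condition, as one sees by spreading out a Chevalley decomposition. We may therefore assume that $S$ is affine and of finite type over $\mathbb Z$.

By (K), it suffices to show that each reduced irreducible component $Z$ of $G$ is an AF scheme. Replace $S$ by the reduced closure of the image of $Z$. Let $Z_0$ be the reduced closure of the identity component of the generic fibre. Multiplication by a suitable integer maps $Z$ to $Z_0$. This map is quasi-finite and separated, hence quasi-affine. So it suffices to treat $Z_0$.

• *A morphism to projective space.* Apply Lemma 3.1, and apply Proposition 3.4 at every closed point of $S$. By flat base change, the sections obtained are linear combinations of sections on $\mathcal A$.

The closed points of $\mathcal A$ lie over closed points of $S$. By quasi-compactness, a power of $\lambda$ therefore defines a morphism
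$$h:\mathcal A\longrightarrow\mathbb P^N_S$$
which is quasi-finite on every fibre of $\mathcal A\to S'$.

Let $E$ be as in §3.2 and $m\geq1$. The scheme $\mathcal A_E[m]$ is finite and flat over $E$, hence proper over $k$, and $\lambda^{m^2}$ is trivial on it. Also $G_k[m]$ is finite. Consequently:

(∗) *Each connected component of $\mathcal A_E[m]$ maps onto $E$, and its images in $\mathbb P^N_k$ and in $G_k$ are points.*

Note that all $k$-points of $\mathcal A_E$ and of $G_k$ are torsion.

• *Descent.* The morphism $\pi:Y\to G$ is proper with image $Z_0$. Let $Y\to Z'\to G$ be its Stein factorization, and take $n$ as in Lemma 3.2.

Let $F$ be the fibre of $Y\to Z'$ over a $k$-point. It is connected, and $\pi(F)$ is a torsion point. The fibres of $\ker u$ have bounded order. So $[n]F$ lies set-theoretically in some $\mathcal A_E[m]$, and by (∗) the map $h\circ[n]$ contracts $F$.

By the rigidity lemma, $h\circ[n]$ factors through $Z'$ near each closed point of $Z'$. It therefore comes from a morphism $h':Z'\to\mathbb P^N_S$.

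• *The morphism $h'$ is quasi-finite.* It suffices to check this over the closed points of $S$. Suppose that infinitely many $k$-points of $Z'$ have the same image. Lift them to points $y_i\in Y(k)$. We may assume that these all lie over the same $E$. The points $n\pi(y_i)\in G(k)$ form an infinite set.

Fix $e\in E(k)$. By (∗), there are points $x_i\in\mathcal A_e(k)$ with
$$u(x_i)=n\pi(y_i),\qquad h(x_i)=h([n]y_i).$$
This contradicts the quasi-finiteness of $h$ on $\mathcal A_e$.

So $Z'$ is a quasi-projective scheme. It is finite and surjective over $Z_0$, and (K) concludes the proof. ∎

## 4. Families with seminormal fibres

**Proof of Theorem A(a).** The first assertion follows from Propositions 1.2 and 1.3 and Theorem B.

Now let $S$ be strictly henselian with closed point $s$, and put $P=\mathrm{Pic}_{\mathcal X/S}$. We use only that the fibres of $P$ contain no $\mathbb G_a$. By a limit argument we may thus assume $S$ excellent.

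• *For every $t\in S$, $\dim P_s\le\dim P_t$.* This is Grothendieck's argument [FGA, no. 236, 2.7]. Let $\ell$ be a prime invertible on $S$. The groups governing deformations and obstructions of invertible sheaves are uniquely $\ell$-divisible [Br1, §3.2]. Hence $P[\ell^j]$ is étale over $S$.

Pull back to a strictly henselian trait joining $t$ to $s$. The closure of the generic fibre of $P^\tau$ is flat and contains all the $\ell$-power torsion of $P^0_s$. This torsion is dense in $P_s^0$, which gives the inequality.

• *Translation.* Let $y\in P_s$, and let $z$ be a closed point of $P_s$ in the closure of $y$. Let $Z_1,\dots,Z_c$ be the irreducible components of $P$ through $y$. Let $T_i\subset S$ be the reduced closure of the image of $Z_i$.

By the dimension formula and the previous step, $Z_i$ has dimension at least $\dim T_i+\dim P_s$ at $z$. In an étale chart, cut $Z_i$ by lifts of a system of parameters of its closed fibre at $z$. As $S$ is henselian, this produces a local scheme $T_i'$, finite over $T_i$ and of dimension at least $\dim T_i$. So $T_i'\to T_i$ is surjective, and we have a point $\sigma_i\in P(T_i')$ through $z$.

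The open subspace $\sigma_i+P^\tau_{T'_i}$ of $P_{T_i'}$ is an AF scheme by Theorem B. It contains all points over $y$, because the connected components of $P_s$ are geometrically connected.

Choose a quasi-compact open neighbourhood $U$ of $y$, contained in $\bigcup Z_i$, such that $U_{T_i'}\subset\sigma_i+P^\tau_{T_i'}$ for all $i$. Then $\coprod U_{T'_i}\to U$ is a finite surjection from a separated AF scheme. So $U$ is separated, and it is a scheme by (K). ∎

## 5. Some examples

**5.1. Smooth families.** If $\mathcal X\to S$ is a smooth family, Theorem A(a) and [FV, 3.6] show that $\mathrm{Pic}^\tau_{\mathcal X/S}$ is a *proper scheme*, whether or not it is flat. It need not be projective, as non-projective abelian schemes show [Ra1, XII].

**5.2. Reduced curves.** Let $X\to S$ be a family which is an algebraic space with fibres of dimension one, and let $S$ be noetherian. Then $\mathrm{Pic}^\tau_{X/S}$ is a scheme, and $(\det Rf_*L\otimes\det Rf_*L^{-1})^{-1}$ is relatively ample on it.

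Indeed, over the ring $R$ in the proof of Theorem 2.1, a suitable sum of sections through the smooth locus is an ample divisor. For this polarization, $\Lambda_m$ differs from the stated sheaf by a sheaf coming from the base. Lemma 1.1 then applies. This extends Deligne's theorem to arbitrary reduced curve singularities.

**5.3. The whole Picard functor.** Mumford's conic $x^2+y^2=tz^2$ over $\mathbb R[[t]]$ satisfies both (a) and (b), but its Picard functor is not a scheme [BLR, 8.2]. So $\mathrm{Pic}^\tau$ cannot be replaced by $\mathrm{Pic}$ in Theorem A. Nor can "strictly henselian" be weakened to "henselian".

**5.4. Multiple fibres** (compare [Ra2]). Take a regular genus one fibration over $\mathbb C[[t]]$ with closed fibre $mF$, where $F$ is smooth and $m\ge2$. It satisfies the hypotheses of [Br1, 3.4.1], and $\mathrm{Pic}^\tau$ is smooth with elliptic curves as fibres.

The section $\mathcal O(F)$ is generically zero but not zero, so $\mathrm{Pic}^\tau$ is not separated. It is therefore not a scheme [SGA3, VI$_{\rm B}$, 5.5]. Thus reducedness is needed in Theorem A(b), and separatedness is needed in Theorem B.

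**5.5. Additive groups.** Raynaud constructs a quotient of $\mathbb G_a^2$ by a closed étale subgroup which is not a scheme [Ra1, X.13]. So the hypothesis on $\mathbb G_a$ cannot be removed from Theorem B.

## Appendix. Two results on abelian schemes

### A.1. Semiampleness

We use the following theorem of Witaszek [Wi, Theorem 1.2], which extends work of Cascini and Tanaka. *An invertible sheaf on a scheme proper over an excellent base is relatively semiample if it is so after base change to $\mathbb Q$ and on every fibre of positive characteristic.*

**Lemma A.1.** *Let $R$ be an excellent ring in which the prime $\ell$ is invertible, and let $W$ be a connected proper $R$-scheme. Let $B\to W$ be an abelian scheme such that all the $B[\ell^j]$ are constant. Then every symmetric, rigidified, $W$-ample invertible sheaf $M$ on $B$ is semiample.*

**Proof.** Let $F$ be a reduced connected component of a geometric fibre of $W\to\operatorname{Spec}R$. Let $B_0$ be the fibre of $B$ at a closed point of $F$. The hypothesis identifies the Tate modules of all fibres of $B$.

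• *There is an isogeny $v:B_0\times F\to B_F$.* This step follows ideas of Grothendieck [Gr]. Let $F_i$ be the normalization of an irreducible component of $F$. All the $\ell$-power torsion of the generic fibre of $B_{F_i}$ is rational. By the Lang–Néron theorem, its trace over the ground field has full dimension. Hence $B_{F_i}$ is isogenous to a constant abelian scheme [FC, I.2.7].

It follows that the identification of the Tate modules at two points of $F_i$ comes from a quasi-isogeny. As $F$ is connected, there are an integer $N\geq1$ and isogenies $v_i:B_0\times F_i\to B_{F_i}$ which all induce multiplication by $N$ on Tate modules.

The $v_i$ map $\coprod F_i$ to the separated unramified $F$-scheme $\underline{\mathrm{Hom}}(B_0\times F,B_F)$. The schematic image is finite, unramified and surjective over $F$. It is radicial, since a homomorphism is determined by its action on Tate modules. As $F$ is reduced, this image is a section. It gives $v$.

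• *Positive characteristic.* The symmetric classes in $\mathrm{Pic}(B_0)$ form a discrete set. So $v^*M$ is the pullback of an ample sheaf on $B_0$. Choose an isogeny $w$ with $vw=[m]$. Then $M^{m^2}=w^*v^*M$ is semiample on $B_F$. In positive characteristic, semiampleness extends across nilpotent thickenings by Frobenius. So $M$ is semiample on every fibre of positive characteristic.

• *Characteristic zero.* Here $\ker v$ is an étale subgroup of a constant finite group, so it is constant. Thus $B_F$ is constant, together with its polarization and its level $\ell^2$ structure.

The map from $W_{\mathbb Q}$ to the fine moduli scheme therefore factors through the Stein factorization $W_0$ of $W_{\mathbb Q}\to\operatorname{Spec}R_{\mathbb Q}$. The scheme $W_0$ is affine. The sheaf $M^2$ is the pullback of the Poincaré sheaf along the graph of the polarization. It thus comes from an ample sheaf on an abelian scheme over $W_0$, and is semiample.

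Witaszek's theorem now applies. ∎

### A.2. Theta series

Keep the notation $W,E,H,B,\lambda,M$ of §3.2, with $H$ pulled back to $W$.

**Lemma A.2.** *Let $P$ be a cubical invertible sheaf on $H$, algebraically trivial on the generic fibre. Suppose its completion along $E$ is the pullback of a cubical sheaf $Q$ on $B$. Then for all large $N$ and all $j\geq1$, every section $\sigma$ of $(M^N\otimes Q)^j$ on $B$ agrees on $H_E$ with a section of $(\lambda^N\otimes P)^j$ on $H$.*

**Proof.** Cover the completion of $W$ along $E$ by finitely many connected affine open sets $\operatorname{Spf}C$. Each $C$ is a regular domain, complete for the radical ideal $I$ of $E$. Let $K$ be its fraction field, and let $\mathsf X$ be the character group of the toric part of $H$.

• *Fourier expansions.* We recall the theory of Mumford and Faltings–Chai ([FC, II.5–6]; see also [La, §§4.2–4.3]). Let $\mathcal L$ be a cubical sheaf on $H_C$, ample on the generic fibre, with a descent $\mathcal M$ of its completion to $B_C$. A section $\theta$ of $\mathcal L$ on $H_K$ has Fourier coefficients
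$$\sigma_\chi(\theta)\in H^0(B_C,\mathcal M\otimes\mathcal O_\chi)\otimes K,\qquad\chi\in\mathsf X.$$

There are a period lattice $\mathsf Y$ and a homomorphism $c:\mathsf Y\to B(C)$, both depending only on $H$. The polarization induces an injection $\phi:\mathsf Y\to\mathsf X$. Over $K$ there are isomorphisms $\psi(y):t^*_{c(y)}\mathcal M\to\mathcal M\otimes\mathcal O_{\phi(y)}$ with the following properties.

- **(F1)** For each $\sigma\in H^0(B_C,\mathcal M)$ there is a unique $\theta$ with $\sigma_0(\theta)=\sigma$ and $\sigma_\chi(\theta)=0$ for $\chi\notin\phi(\mathsf Y)$. It satisfies $\sigma_{\phi(y)}(\theta)=\psi(y)\,t^*_{c(y)}\sigma$.
- **(F2)** $\psi(y)$ is a rational section of an invertible $C$-module. Its divisor is a polynomial function of $y$ of degree at most two, without constant term. This function is functorial and additive in $(\mathcal L,\mathcal M)$, and its quadratic part depends only on the polarization.
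- **(F3)** For each $n$, $\psi(y)$ is regular and zero modulo $I^n$ for all but finitely many $y$.

• *Positivity.* Let $q(y)$ be the divisor attached to $(\lambda,M)$. It is even by symmetry, so it is a quadratic form. The divisor attached to $(\lambda\otimes P,M\otimes Q)$ is $q+l$, with $l$ linear. For $\mathcal L=(\lambda^N\otimes P)^j$ it is therefore $j(Nq+l)$.

Only finitely many prime divisors $v$ of $\operatorname{Spec}C$ occur in $q$ and $l$. Applying (F3) to the multiples of $y$ shows that $q_v\geq0$ and that $l_v$ vanishes on the kernel of $q_v$. On the quotient lattice $q_v$ is positive definite. Hence $(N-1)q+l\ge0$ for large $N$.

Likewise, for $y\ne0$, the support of $q(y)=m^{-2}q(my)$ contains $V(I)$. Since $I$ is radical, the $\psi(y)$ attached to $\mathcal L$ are regular and zero modulo $I$ for all $y\ne0$.

• *Regularity.* Let $\theta$ be given by (F1). Its Fourier series is a regular section on the formal completion, congruent to $\sigma$ modulo $I$. So $\theta$ has no pole at the points above $V(I)$.

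Its polar divisor is a union of inverse images of prime divisors of $\operatorname{Spec}C$. Each such prime divisor meets $V(I)$, because $I$ lies in the Jacobson radical. Hence $\theta$ is regular on $H_C$.

• *Gluing.* Let $\mathcal V$ be the direct image of $\mathcal L$ on $W$. It is torsion-free of finite generic rank. It therefore embeds in the sheaf of jets of $\mathcal L$ of some finite order along the zero section, so it is coherent.

By flat base change and the uniqueness in (F1), the local sections $\theta$ glue to a section of the completion of $\mathcal V$ along $E$. Since $W$ is proper over the complete ring $R$, this comes from a section of $\mathcal V$ on $W$. ∎
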